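\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\D{\mathbf D}
\def\h{\mathbf h}
\def\y{\mathbf y}
\def\O{\mathcal O}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\E{\mathcal E}
\def\V{\mathcal V}
\def\H{\mathfrak H}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\Re{\operatorname{Re}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\Dom{\operatorname{Dom}}
\newcommand{\st}[2]{\smallskip\noindent\textbf{#1.} {\itshape #2}\par\smallskip}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\epf}{\hfill$\square$\par\smallskip}

\begin{document}

\title[Uniform boundary observability]{Uniform boundary observability for elliptic operators of arbitrary order with periodic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

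\begin{abstract}
In a bounded Lipschitz domain $\O\subset\R^d$, we consider the matrix operator $A_{D,\eps}=b(\D)^*g(x/\eps)b(\D)$ of order $2p\ge2$ with the Dirichlet condition. The periodic matrix $g$ is only assumed to be bounded and uniformly positive definite. For solutions of $(A_{D,\eps}-\lambda)u=f$, we prove two-sided estimates between the energy and the boundary flux. They are uniform in $\eps$ and in $0\le\lambda\le\lambda_0\eps^{-2p}$. As a consequence, the equation $\partial_t^2u+A_{D,\eps}u=0$ is uniformly observable and controllable from the boundary in a spectral interval of length of order $\eps^{-2p}$; for $p\ge2$ any positive time suffices. For $p=1$, this extends the range $\lambda\lesssim\eps^{-1}$ of Kenig, Lin and Shen (eigenfunctions) and the range $\lambda\lesssim\eps^{-2/3}$ of Lin and Shen (waves) to $\lambda\lesssim\eps^{-2}$ in every dimension. This order cannot be improved.
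\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Homogenization at high frequencies}

We work with the class of operators studied by A.~A.~Kukushkin and T.~A.~Suslina [KuSu]:
\[
A_\eps=b(\D)^*g(x/\eps)b(\D),\qquad \eps>0. \tag{0.1}
\]
Here $b(\D)$ is a homogeneous $(m\times n)$-matrix operator of order $p$ whose symbol has rank $n$, and $g$ is periodic, bounded and uniformly positive definite. The class includes the operators of acoustics and elasticity ($p=1$) and of plate theory ($p=2$).

M.~Sh.~Birman and T.~A.~Suslina [BSu] treated homogenization for $p=1$ as a spectral threshold effect. Their approach was carried to higher order by N.~A.~Veniaminov [V] and in [KuSu]. One of the results of [KuSu] is the estimate
\[
\|(A_\eps-\zeta I)^{-1}-(A^0-\zeta I)^{-1}\|_{L_2(\R^d)\to L_2(\R^d)}\le C\eps|\zeta|^{1/2p-1}, \tag{0.2}
\]
where $A^0$ is the effective operator and $\zeta$ lies outside a sector around the positive half-line. Relative to the size $|\zeta|^{-1}$ of the resolvent, the error is small whenever $|\zeta|\ll\eps^{-2p}$. For bounded domains, see [Su] and [NSX].

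In vibration problems the spectral parameter lies on the spectrum, where such approximations say little. One then asks whether the basic estimates for waves in a homogeneous medium hold for $A_\eps$ in the same range of frequencies, uniformly in $\eps$.

The central example is the following. Let $p=n=1$, and let $A_{D,\eps}$ be the operator (0.1) in a smooth bounded domain $\O$ with the Dirichlet condition. If $g$ is constant, the Rellich identity shows that a normalized eigenfunction with eigenvalue $\lambda$ satisfies
\[
c\lambda\le\int_{\partial\O}|\nabla u|^2\,dS\le C\lambda. \tag{0.3}
\]
Likewise, for large $T$, a solution of $\partial_t^2u+A_{D,\eps}u=0$ with energy $\E$ satisfies
\[
cT\E\le\int_0^T\!\!\int_{\partial\O}|\nabla u|^2\,dS\,dt\le CT\E. \tag{0.4}
\]
The left inequality in (0.4) is called \emph{boundary observability}. It is dual to exact boundary controllability.

The question of uniformity in $\eps$ for periodic $g$ goes back to J.-L.~Lions [Li]. M.~Avellaneda, C.~Bardos and J.~Rauch [ABR] showed that uniformity fails for unrestricted data. So the problem is to find how large a spectral interval $[0,\Lambda(\eps)]$ can be allowed.

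For $d=1$ the answer is $\Lambda(\eps)\asymp\eps^{-2}$ (C.~Castro and E.~Zuazua [CZ], [C]). G.~Lebeau [Le] reached this range in higher dimensions when only the density oscillates, and the principal part of the operator does not. For oscillating principal coefficients and $d\ge2$, the best results known to us concern Lipschitz $g$ and smooth domains. C.~Kenig, F.~Lin and Z.~Shen [KLS] proved (0.3) for $\lambda\le c\eps^{-1}$, and the upper bound $C\lambda(1+\eps\lambda)$ for $\lambda<\eps^{-2}$. F.~Lin and Z.~Shen [LS] proved (0.4) with $\Lambda(\eps)\asymp\eps^{-2/3}$.

\subsection{Main results}

We reach the range $\Lambda(\eps)\asymp\eps^{-2p}$ for the whole class (0.1): in every dimension, for systems of every order, with measurable coefficients, and in Lipschitz domains.

Extend $u\in\Dom A_{D,\eps}$ by zero to $\R^d$. The \emph{boundary flux} of $u$ is the distribution
\[
N_\eps u:=A_\eps u-A_{D,\eps}u\in H^{-p}(\R^d;\C^n), \tag{0.5}
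\]
which is supported on $\partial\O$. For $p=1$ it is the conormal derivative. For a clamped plate it consists of the bending moment and the shear force. We measure it in the norm
\[
\|F\|_{(\eps)}^2:=\eps^{-1}\int_{\R^d}(\eps^{-2}+|\xi|^2)^{-p}|\wh F(\xi)|^2\,d\xi. \tag{0.6}
\]
For $p=1$ this norm is at most $C\|F\|_{L_2(\partial\O)}$.

Theorem 5.1 states that, for $0\le\lambda\le\lambda_0\eps^{-2p}$ and $f=(A_{D,\eps}-\lambda)u$,
\begin{align}
\|N_\eps u\|_{(\eps)}^2&\le C\bigl(\|A_{D,\eps}^{1/2}u\|^2+(1+\lambda)^{1/p-1}\|f\|^2\bigr), \tag{0.7}\\
\|A_{D,\eps}^{1/2}u\|^2&\le C\bigl(\|N_\eps u\|_{(\eps)}^2+(1+\lambda)^{1/p-1}\|f\|^2\bigr). \tag{0.8}
\end{align}
In (0.8) it suffices to know the flux near the part of the boundary given by the multiplier condition of Lions. If $\partial\O\in C^{1,\sigma}$, the flux can be replaced by the mean energy in the boundary layer of width $\eps$. If $p=1$, $g$ is Lipschitz and $\partial\O\in C^{1,1}$, it can be replaced by $\nabla u$ on the boundary.

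Theorem 5.2 gives the corresponding uniform estimates for the hyperbolic equation, and Corollary 5.3 gives uniformly bounded boundary controls. In particular, \emph{both} (0.3) \emph{and} (0.4) \emph{hold with $\Lambda(\eps)=c\eps^{-2}$ for every $d$}. An example in Subsection 5.4 shows that, for $p=1$, both sides of the estimates can fail at $\lambda\asymp\eps^{-2}$.

\subsection{The method}

The results of [KLS] and [LS] are obtained by comparison with the effective operator. That comparison breaks down long before $\lambda$ reaches $\eps^{-2}$. Our proof uses neither the effective operator nor correctors.

After scaling, we deal with a fixed periodic operator $A$ in a large domain. The Rellich multiplier $\langle\h,\nabla\rangle u$ is not available, because derivatives do not commute with $A$. But the shift $\tau$ by a lattice vector $\h$ does. If $\h$ points into the domain, then the nonnegative powers of $\tau$ locally preserve the Dirichlet condition. We therefore use the multiplier $M(\tau)u$, where $M$ is analytic in the unit disc.

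We choose the real part of $M$ on the circle to be nonnegative and to \emph{vanish identically near the point} $1$. It then selects frequencies at which $A-\lambda$ is positive definite, and it produces a positive term comparable to the squared flux. This term replaces the boundary integral of the Rellich identity. The imaginary part of $M$ acts at low frequencies as the derivative $\langle\h,\nabla\rangle$, and it produces the volume integral. To pass from the flux to the energy in the boundary layer, we use complex quasimomenta.

Several ingredients are borrowed. Lattice differences were used in Rellich estimates at zero frequency by C.~Kenig and Z.~Shen [KS]. Inward translations were used as test functions in Lipschitz domains by G.~Savar\'e [Sa]. Lemma 4.1 is a periodic version of the averaging over circles in the Malgrange--Ehrenpreis theorem; see [H, \S7.3]. The passage from stationary estimates to observability follows N.~Burq and M.~Zworski [BuZ] and L.~Miller [Mi], and the treatment of low frequencies in short time follows A.~Haraux [Ha].

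\subsection{Plan of the paper}

In \S1, observability is deduced from stationary estimates in an abstract setting. In \S2, we introduce the periodic operator and construct the multiplier. The two-sided estimate for the flux in a dilated domain is proved in \S3, and the boundary layer is studied in \S4. In \S5, the scaling transformation yields the main results, and their sharpness is discussed.

\subsection{Notation}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product in $L_2(\R^d)$. The latter also denotes the duality between $H^{-p}$ and $H^p$. We put $\|u\|_s^2=\int(1+|\xi|^2)^s|\wh u|^2d\xi$ and $\D=-i\nabla$. The symbol $\D^ju$ stands for the collection of all derivatives of order $j$. Functions of class $H_0^p$ or $L_2$ in a domain are extended by zero. The open ball with center $x$ and radius $r$ is $B(x,r)$. Positive constants $C$, $c$ may change from line to line. They never depend on $\eps$, $L$, $\lambda$ or $u$.

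\section{Abstract scheme: observability from stationary estimates}

\subsection{Observability in large time}

Let $\A\ge c_0I$, $c_0>0$, be a selfadjoint operator in a finite-dimensional Hilbert space $\H$. Let $\B$ be a linear operator from $\H$ to another Hilbert space. In this section $\|\cdot\|$ denotes the norms of these spaces. No constant will depend on $\dim\H$.

\st{Condition 1.1}{There are $C_0>0$ and $\gamma\in[0,1)$ such that, for all $\lambda\ge0$ and $u\in\H$,
\begin{align}
\|\B u\|^2&\le C_0\bigl(\|\A^{1/2}u\|^2+\|(\A-\lambda)u\|^2\bigr), \tag{1.1}\\
\|\A^{1/2}u\|^2&\le C_0\bigl(\|\B u\|^2+(1+\lambda)^{-\gamma}\|(\A-\lambda)u\|^2\bigr). \tag{1.2}
\end{align}}

We consider solutions $u:\R\to\H$ of the equation $u''+\A u=0$. Their energy $\E(u)=\|\A^{1/2}u\|^2+\|u'\|^2$ does not depend on time.

\st{Theorem 1.2}{Under Condition \textup{1.1}, every solution satisfies
\begin{align}
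\int_0^T\|\B u\|^2dt&\le C(1+T)\E(u),\qquad T>0, \tag{1.3}\\
T\E(u)&\le C\int_0^T\|\B u\|^2dt,\qquad T\ge T_0. \tag{1.4}
\end{align}
The constants $C$ and $T_0$ depend only on $c_0$ and $C_0$.}

\pf Take a real function $\eta\in C_0^\infty(\R)$ and put $f=2\eta'u'+\eta''u$. The Fourier transformation in time gives $(\A-s^2)\wh{\eta u}(s)=\wh f(s)$. Note that $\|u'\|^2\le\E$ and $\|u\|^2\le\E/c_0$. We apply (1.1) with $\lambda=s^2$ and integrate in $s$:
\[
\int\eta^2\|\B u\|^2dt\le C_0\int(\eta^2\E+\|f\|^2)\,dt.
\]
Choosing $\eta=1$ on $[0,T]$, with transition intervals of unit length, we get (1.3).

Next, $(\|u\|^2)''=2\E-4\|\A^{1/2}u\|^2$. We multiply this by $\eta^2/2$, integrate, and use (1.2) in the same way:
\[
\begin{aligned}
\E\int\eta^2dt&\le2C_0\int\eta^2\|\B u\|^2dt\\
&\quad+2C_0\int(1+s^2)^{-\gamma}\|\wh f(s)\|^2ds+\frac12\int|(\eta^2)''|\,\|u\|^2dt.
\end{aligned} \tag{1.5}
\]
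Let $\eta(t)=\eta_1(t/T)$ with a fixed nonzero $\eta_1\in C_0^\infty(0,1)$, and let $T\ge1$. The left-hand side equals $cT\E$, and the last two terms are at most $C\E/T$. This implies (1.4). \epf

\subsection{Observability in arbitrary time}

\st{Theorem 1.3}{Suppose that Condition \textup{1.1} holds with $\gamma>0$. Suppose also that, for each $\Lambda$, the number of eigenvalues of $\A$ in $[0,\Lambda]$ is at most $\mathfrak n(\Lambda)$, where $\mathfrak n\ge1$. Then for every $T>0$
\[
\E(u)\le C\int_0^T\|\B u\|^2dt,
\]
where $C$ depends only on $c_0$, $C_0$, $\gamma$, $T$ and the function $\mathfrak n$.}

\pf Write $u=\sum e^{i\omega t}u_\omega$, where $\omega\in\R$ and $\A u_\omega=\omega^2u_\omega$. Then $\E=2\sum\omega^2\|u_\omega\|^2$. Use (1.5) with a fixed nonzero $\eta\in C_0^\infty(T/4,3T/4)$. We have $\wh f(s)=\sum(\omega^2-s^2)\wh\eta(s-\omega)u_\omega$. Since $\wh\eta$ decreases rapidly,
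\[
\int(1+s^2)^{-\gamma}(\omega^2-s^2)^2|\wh\eta(s-\omega)|^2ds\le C(1+\omega^2)^{1-\gamma}.
\]
So the last two terms in (1.5) are at most $C\sum(1+\omega^2)^{1-\gamma}\|u_\omega\|^2$. Hence there is $\omega_1>0$ such that
\[
\E(u)\le C\int_{T/4}^{3T/4}\|\B u\|^2dt\quad\text{if }u_\omega=0\text{ for }|\omega|\le\omega_1. \tag{1.6}
\]

Now let $u$ be arbitrary. It has at most $k=2\mathfrak n(\omega_1^2)$ frequencies $\nu$ in $[-\omega_1,\omega_1]$. Put $\delta=T/4k$. For each such $\nu$, apply in turn the operation
\[
u(t)\mapsto u(t)-\frac1{2\delta}\int_{-\delta}^\delta e^{-i\nu s}u(t+s)\,ds.
\]
It multiplies $u_\omega$ by $1-\sin(\delta(\omega-\nu))/(\delta(\omega-\nu))$. This factor vanishes at $\omega=\nu$, and it is at least $1/2$ for $|\omega|\ge\omega_2:=\omega_1+2/\delta$. The resulting solution $\wt u$ satisfies (1.6), and
$\|\B\wt u\|_{L_2(T/4,3T/4)}\le2^k\|\B u\|_{L_2(0,T)}$.

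Split $u=u^++u^-$, where $u^+$ contains the frequencies $|\omega|\ge\omega_2$. We have shown that $\E(u^+)\le C\int_0^T\|\B u\|^2dt$. By (1.3), $\int_0^T\|\B u^-\|^2dt$ has the same bound.

The coordinates of $\B u^-$ in an orthonormal basis solve an equation $\prod_\omega(\partial_t-i\omega)y=0$ of order at most $2\mathfrak n(\omega_2^2)$, with $|\omega|\le\omega_2$. For such equations, $\int_0^{T_0}|y|^2dt\le C\int_0^T|y|^2dt$. Indeed, both integrals are positive definite forms in the Cauchy data, and they depend continuously on the roots, which range over a compact set. Therefore (1.4) with $T=T_0$ gives the required bound for $\E(u^-)$. \epf

\section{Periodic differential operators. Functions of a lattice shift}

\subsection{The operator $A$}

Let $d\ge1$ and $p\ge1$. Let $b(\D)=\sum_{|\alpha|=p}b_\alpha\D^\alpha$, where the $b_\alpha$ are constant $(m\times n)$-matrices and
\[
b(\xi)^*b(\xi)\ge\alpha_0|\xi|^{2p}\mathbf 1_n,\qquad\xi\in\R^d,\quad\alpha_0>0.
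\]
Let $g(x)>0$ be a Hermitian $(m\times m)$-matrix, periodic with respect to a lattice $\Gamma$, with $g,g^{-1}\in L_\infty$. We put $a[u,v]=(g\,b(\D)u,b(\D)v)$. This form defines a bounded operator $A:H^p(\R^d;\C^n)\to H^{-p}(\R^d;\C^n)$, and
\[
c_*\int|\xi|^{2p}|\wh u|^2d\xi\le a[u,u]\le C\|\D^pu\|^2,\qquad c_*=\alpha_0\|g^{-1}\|_{L_\infty}^{-1}. \tag{2.1}
\]
For $0\le\lambda\le1$ we write $q[u,v]=a[u,v]-\lambda(u,v)$.

Let $\Omega$ be a cell of $\Gamma$, let $\wt\Gamma$ be the dual lattice, and let $\wt\Omega$ be its central Brillouin zone. Let $2r_0$ be the length of the shortest nonzero vector of $\wt\Gamma$. As in [KuSu], $\Pi$ denotes the Fourier multiplier whose symbol is the characteristic function of $\wt\Omega$. We put $\kappa(\xi)=\dist(\xi,\wt\Gamma)$. Then $\kappa$ is bounded, $\kappa(\xi)\le|\xi|$, and $\kappa(\xi)=|\xi|$ in $\wt\Omega$.

If $\psi(\xi)$ is a bounded $\wt\Gamma$-periodic function, then the Gelfand transformation turns $\psi(\D)$ into multiplication by the scalar $\psi(k)$ in the fiber with quasimomentum $k$. Hence $\psi(\D)$ commutes with multiplication by bounded $\Gamma$-periodic functions, and therefore with $A$.

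\st{Lemma 2.1}{Let $0<\rho\le1$ and $\lambda\le c_*\rho^{2p}/2$. If $w\in H^p$ and $\wh w=0$ on the set $\{\kappa<\rho\}$, then
\[
q[w,w]\ge c\rho^{2p}\|w\|_p^2. \tag{2.2}
\]
If $\psi$ is $\wt\Gamma$-periodic and vanishes on $\{\kappa<\rho\}$, then
\[
\|\psi(\D)u\|_p\le C\rho^{-2p}\sup|\psi|\,\|(A-\lambda)u\|_{-p},\qquad u\in H^p. \tag{2.3}
\]}

\pf For $|\xi|\ge\rho$ we have $c_*|\xi|^{2p}-\lambda\ge c_*|\xi|^{2p}/2\ge c\rho^{2p}(1+|\xi|^2)^p$. So (2.2) follows from (2.1). For $w=\psi(\D)u$ we have $q[w,w]=((A-\lambda)u,\overline\psi(\D)w)$, which gives (2.3). \epf

\subsection{The multiplier}

Fix an even $2\pi$-periodic function $\mu\in C^\infty(\R)$ such that $\mu\ge0$, $\mu=0$ on $[-2,2]$, and
\[
\frac1{2\pi}\int_{-\pi}^\pi\frac{\mu(\theta)^2}{1-\cos\theta}\,d\theta=1.
\]
Let $\mu_j$ and $\phi_j$ be the Fourier coefficients of $\mu$ and $\mu^2$. They are real, even in $j$ and rapidly decreasing, and $\mu_0>0$. Since $\mu(0)=0$ and
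$\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\cos j\theta}{1-\cos\theta}\,d\theta=|j|$, we have
\[
\sum_j\phi_j=0,\qquad\sum_j|j|\phi_j=-1. \tag{2.4}
\]

Let $0\ne\h\in\Gamma$ and $(\tau u)(x)=u(x-\h)$. We define
\[
\Phi=\sum_j\mu_j\tau^j=\mu(\langle\h,\D\rangle),\qquad K=\sum_j(\operatorname{sgn}j)\,\phi_j\tau^j,
\]
\[
M=\Phi^2+K=\phi_0I+2\sum_{j\ge1}\phi_j\tau^j. \tag{2.5}
\]
These operators commute with $A$. The operator $\Phi$ is selfadjoint, $K$ is skew-adjoint, and $M$ \emph{contains only nonnegative powers of $\tau$}.

By (2.4), the symbols of $M$ and $K$ are $O(\kappa(\xi))$, and the symbol of $K$ equals $i\langle\h,\xi\rangle+O(|\xi|^2)$ near zero. Consequently,
\[
\|Mu\|\le C\|\D u\|,\qquad|\wh z(\xi)|\le C\kappa(\xi)|\xi|\,|\wh u(\xi)|\quad\text{for }z=Ku-\langle\h,\nabla\rangle\Pi u. \tag{2.6}
\]

We also need $\wt\Phi=\wt\mu(\langle\h,\D\rangle)$, where $\wt\mu$ is smooth, even and $2\pi$-periodic, $\wt\mu=0$ on $[-1,1]$, and $\wt\mu=1$ on $[2,\pi]$. Then $\wt\Phi\Phi=\Phi$. The symbols of $\Phi$ and $\wt\Phi$ vanish on the set $\{\kappa<|\h|^{-1}\}$.

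\subsection{Commutators with slowly varying functions}

Let $\beta\in C_0^\infty(\R^d)$ be real, let $L\ge1$, and put $\beta_L(x)=\beta(x/L)$. Let $G=\sum G_j\tau^j$ with rapidly decreasing scalar coefficients. Then
$[\beta_L,G]=\sum G_j\bigl(\beta_L-\beta_L(\cdot-j\h)\bigr)\tau^j$. The Taylor formula gives
\[
\|[\beta_L,G]\|_{H^p\to H^p}\le CL^{-1},\qquad
\Bigl\|[\beta_L,G]-\langle\h,\nabla\beta_L\rangle\sum_jjG_j\tau^j\Bigr\|_{L_2\to L_2}\le CL^{-2}. \tag{2.7}
\]
By the Leibniz rule,
\[
\begin{gathered}
\|[b(\D),\beta_L]v\|\le C\sum_{i=1}^pL^{-i}\|\D^{p-i}v\|,\\
|q[\beta_Lv,w]-q[v,\beta_Lw]|\le CL^{-1}\|v\|_p\|w\|_p.
\end{gathered} \tag{2.8}
\]

\section{The operator $A$ in a dilated domain. Estimates for the boundary flux}

\subsection{Inward vectors}

Let $\O\subset\R^d$ be a bounded Lipschitz domain. We say that a vector $\h\ne0$ is \emph{inward on} a compact set $\mathcal K$ if, for some $r>0$,
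\[
B(y+t\h,rt)\subset\O\quad\text{whenever }\ 0<t\le r,\ \ y\in\overline\O,\ \ \dist(y,\mathcal K)\le r. \tag{3.1}
\]
The vectors that are inward at a point $x\in\overline\O$ form an open cone. It is nonempty because $\O$ is Lipschitz. A vector that is inward at $x$ is also inward on a neighborhood of $x$. Fix $x_0\in\R^d$ and consider the closed set
\[
\Sigma(x_0)=\{x\in\partial\O:\ x-x_0\text{ is not inward at }x\}. \tag{3.2}
\]
If $\partial\O\in C^1$ and $\nu$ is the outer normal, then $\Sigma(x_0)=\{x:\langle x-x_0,\nu(x)\rangle\ge0\}$. We fix a real function $\vartheta\in C_0^\infty(\R^d)$ equal to $1$ near $\Sigma(x_0)$. In particular, one may take $\vartheta=1$ near all of $\partial\O$.

By the \emph{problem data} we mean $d$, $p$, $b$, $\Gamma$, $\|g\|_{L_\infty}$, $\|g^{-1}\|_{L_\infty}$, $\O$, $x_0$ and $\vartheta$. All constants in this section depend only on these data.

\st{Lemma 3.1}{There are finitely many real functions $\beta_l\in C_0^\infty(\R^d)$, vectors $\h_l\in\Gamma$ and signs $s_l=\pm1$ with the following properties.

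$1^\circ$. The vector $\h_l$ is inward on $\supp\beta_l$.

$2^\circ$. Near $\overline\O$ we have $\sum_l\beta_l^2>0$ and $\sum_ls_l\beta_l(x)^2\h_l=x-x_0$.

$3^\circ$. If $s_l=-1$, then $\vartheta=1$ near $\partial\O\cap\supp\beta_l$.}

\pf Let $x\in\overline\O$. Lattice directions are dense, so there is a basis of $\R^d$ consisting of vectors of $\Gamma$ that are inward at $x$. If $x\in\partial\O\setminus\Sigma(x_0)$, then $x-x_0$ lies in the open cone of inward vectors, and we choose the basis so that $x-x_0$ has positive coordinates. Let $c_i(y)$ be the coordinates of $y-x_0$ in this basis.

Take a small closed ball $U$ about $x$ on which the basis vectors are inward. If $x\in\partial\O\setminus\Sigma(x_0)$, we may assume that $c_i>0$ on $U$. Otherwise we may assume that $U\subset\O$ or that $\vartheta=1$ near $U$, and we write $c_i=(c_i+C)-C$ with $c_i+C>0$ on $U$.

Choose finitely many such balls and smooth functions $\eta$ supported in their interiors, with $\sum\eta^2=1$ near $\overline\O$. For balls of the first kind take the functions $\eta\sqrt{c_i}$ with sign $+$. For the other balls take $\eta\sqrt{c_i+C}$ with sign $+$ and $\eta\sqrt C$ with sign $-$. To each function attach the $i$-th basis vector. \epf

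\subsection{The main estimate}

Let $L\ge1$ and $\O_L=L\O$. We consider functions $u\in H_0^p(\O_L;\C^n)$ such that
\[
(A-\lambda)u=f+F,\qquad f\in L_2(\O_L;\C^n),\qquad(F,v)=0\ \text{ for }v\in H_0^p(\O_L;\C^n). \tag{3.3}
\]
Then $F\in H^{-p}(\R^d;\C^n)$ is supported on $\partial\O_L$. We put
\[
W^2=a[u,u]+\lambda\|u\|^2,\qquad R=\|f\|\,\|\D u\|+\|f\|^2,\qquad Z=\|(A-\lambda)u\|_{-p}.
\]
The Friedrichs inequality gives
\[
\|\D^ju\|\le CL^{p-j}W,\quad0\le j\le p;\qquad|q[u,u]|=|(f,u)|\le CLR. \tag{3.4}
\]
Since $\lambda\le1$, we also have
\[
Z\le CW,\qquad\bigl|Z-\|F\|_{-p}\bigr|\le\|f\|. \tag{3.5}
\]

\st{Theorem 3.2}{There is $\lambda_0\in(0,1]$ such that, for $L\ge1$ and $0\le\lambda\le\lambda_0$, relation \textup{(3.3)} implies
\begin{align}
\|F\|_{-p}^2&\le C(L^{-1}W^2+R), \tag{3.6}\\
L^{-1}W^2&\le C(\|\vartheta_LF\|_{-p}^2+R). \tag{3.7}
\end{align}
The constants $\lambda_0$ and $C$ depend only on the problem data.}

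The proof occupies the rest of this section. We put $\rho_1=\min\{1,\min_l|\h_l|^{-1}\}$ and assume from now on that $\lambda\le\min\{1,c_*\rho_1^{2p}/2\}$.

\subsection{Estimates for one direction}

In this subsection, $(\beta,\h)$ is one of the pairs $(\beta_l,\h_l)$, and $\Phi$, $K$, $M$ are the operators corresponding to $\h$. Let $r$ be the number from (3.1) for $\mathcal K=\supp\beta$, and let $r'=r/(1+|\h|)$. We write $\chi=\beta_L^2$ and $w=\Phi u$. By (2.3),
\[
\|w\|_p\le CZ. \tag{3.8}
\]

\st{Lemma 3.3}{We have $|q[u,\chi Mu]|\le C(R+L^{-2}W^2)$.}

\pf By (3.3), $q[u,\chi Mu]=(f,\chi Mu)+(F,\chi Mu)$. The first term is at most $CR$ in modulus, by (2.6).

Let $0\le j\le r'L$. If $y\in\O_L$ and $y+j\h\in\supp\chi$, then $y+j\h\in\O_L$ by (3.1). Hence $\chi\tau^j$ maps $C_0^\infty(\O_L)$ into itself. So $\chi\tau^ju\in H_0^p(\O_L)$ and $(F,\chi\tau^ju)=0$. By (2.5), only the terms with $j>r'L$ remain. The coefficients $\phi_j$ decrease rapidly, so (3.4) and (3.5) give
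\[
|(F,\chi Mu)|\le CL^{-p-2}\|F\|_{-p}\|u\|_p\le CL^{-2}(W+\|f\|)W.
\]
The claim follows. \epf

\st{Lemma 3.4}{We have
\begin{align}
\Re q[u,\chi\Phi^2u]&\ge c\|\beta_Lw\|_p^2-CL^{-1}Z^2, \tag{3.9}\\
|q[u,\chi\Phi^2u]|&\le CZ(\|f\|+\|\beta_LF\|_{-p}). \tag{3.10}
\end{align}}

\pf We use (2.7), (2.8), (3.8) and the inequality $|q[u,v]|\le Z\|v\|_p$. Since $\Phi$ is selfadjoint and commutes with $A$,
\[
q[u,\chi\Phi w]=q[w,\chi w]+q[u,[\chi,\Phi]w]=q[\beta_Lw,\beta_Lw]+O(L^{-1}Z^2).
\]
Next, $w=\wt\Phi w$, so $\|\beta_Lw-\wt\Phi\beta_Lw\|_p\le CL^{-1}Z$. Applying (2.2) to $\wt\Phi\beta_Lw$, we obtain (3.9). Estimate (3.10) follows from the identity $q[u,\chi\Phi^2u]=(\beta_L(f+F),\beta_L\Phi w)$ and (3.8). \epf

The next lemma recovers the flux from $w$. It uses the fact that the shifted copies of the boundary are separated from each other.

\st{Lemma 3.5}{We have $\|\beta_LF\|_{-p}\le C(\|\beta_Lw\|_p+\|f\|+L^{-1}Z)$.}

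\pf Choose a smooth function $\eta$ that equals $1$ near $\partial\O_L$, is supported in the open $(r/2)$-neighborhood of $\partial\O_L$, and has derivatives bounded uniformly in $L$. For $\varphi\in H^p(\R^d)$ put $v=\beta_L\eta\varphi$. Then $(\beta_LF,\varphi)=(F,v)$.

We claim that $\supp\tau^jv$ does not meet $\partial\O_L$ if $0<|j|\le r'L$. Suppose that $x\in\supp v$ and $y=x+j\h\in\partial\O_L$. Take $x'\in\partial\O_L$ with $|x-x'|<r/2$. Both $x'/L$ and $y/L$ lie within distance $r$ of $\supp\beta$. If $j>0$, then (3.1) gives $y\in B(x'+j\h,rj)\subset\O_L$. If $j<0$, it gives $x'\in B(y+|j|\h,r|j|)\subset\O_L$. Both inclusions are impossible, and the claim is proved.

Since the $\mu_j$ decrease rapidly, it follows that
\[
|\mu_0(F,v)-(F,\Phi v)|\le CL^{-1}\|F\|_{-p}\|\varphi\|_p.
\]
On the other hand, $(F,\Phi v)=q[w,\beta_L\eta\varphi]-(f,\Phi v)$. By (2.8) and (3.8),
\[
|(F,\Phi v)|\le C(\|\beta_Lw\|_p+L^{-1}Z+\|f\|)\|\varphi\|_p.
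\]
It remains to use (3.5) and the inequality $\mu_0>0$. \epf

We turn to the operator $K$. Put
\[
\y=(g^{1/2}b(\D)u,\ \lambda^{1/2}u),\qquad J=\operatorname{diag}(\mathbf 1_m,-\mathbf 1_n),\qquad Y=\|\kappa(\D)\y\|.
\]
Then $\|\y\|=W$, $(J\y,\y)=q[u,u]$ and $Y\le CW$. For a smooth real vector field $X$ we define
\[
\V(X)=-\frac12(J\y,(\operatorname{div}X)\y)+\Re\sum_{j=1}^d\bigl(g\,b(\D)u,\ [b(\D),X_j]\,\partial_j\Pi u\bigr).
\]
This expression is linear in $X$. It depends only on the values of $X$ near $\overline{\O_L}$.

\st{Lemma 3.6}{We have $|\V(\chi\h)|\le CL^{-1}W^2$ and
\[
|\Re q[u,\chi Ku]-\V(\chi\h)|\le C(L^{-1}WY+L^{-2}W^2). \tag{3.11}
\]}

\pf The first bound follows from (2.8) and (3.4). Since $K$ commutes with $g^{1/2}b(\D)$,
\[
q[u,\chi Ku]=(J\y,\chi K\y)+(g\,b(\D)u,[b(\D),\chi]Ku).
\]
As $K^*=-K$, the real part of the first term equals $\frac12(J\y,[\chi,K]\y)$. By (2.7),
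\[
[\chi,K]=\langle\h,\nabla\chi\rangle K_1+O(L^{-2}),\qquad K_1=\sum_j|j|\phi_j\tau^j.
\]
By (2.4), the symbol of $K_1+I$ is $O(\kappa(\xi))$. So this real part differs from $-\frac12(J\y,\operatorname{div}(\chi\h)\y)$ by at most the right-hand side of (3.11).

In the second term we replace $Ku$ by $\langle\h,\nabla\rangle\Pi u$. Let $z$ be the difference, as in (2.6). Since $\kappa(\D)$ commutes with $g^{1/2}b(\D)$, relations (2.1) and (2.6) give $\|\D^{p-1}z\|\le CY$. For $2\le i\le p$, the inequality $\kappa(\xi)\le|\xi|$ and (3.4) give
\[
\|\D^{p-i}z\|\le C\|\D^{p-i+2}u\|\le CL^{i-2}W.
\]
By (2.8), $\|[b(\D),\chi]z\|\le C(L^{-1}Y+L^{-2}W)$. This proves (3.11). \epf

\subsection{Proof of Theorem 3.2: the upper estimate}

Recall that $\Phi^2=M-K$. Lemmas 3.3 and 3.6, together with (3.5) and (3.9), give
$\|\beta_Lw\|_p^2\le C(L^{-1}W^2+R)$.
By Lemma 3.5, $\|\beta_LF\|_{-p}^2$ has the same bound. This holds for each $\beta=\beta_l$, and $\sum\beta_l^2>0$ near $\overline\O$. So (3.6) follows. By (3.5), we also obtain
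\[
Z\le C(L^{-1/2}W+R^{1/2}). \tag{3.12}
\]

\subsection{Proof of Theorem 3.2: the lower estimate}

Let $\chi_l=(\beta_l)_L^2$ and $X=\sum s_l\chi_l\h_l$. By Lemma 3.1, $X=x/L-x_0$ near $\overline{\O_L}$. The Euler identity gives $\sum_j[b(\D),x_j]\partial_j=p\,b(\D)$. Hence
\[
\V(X)=-\frac d{2L}\,q[u,u]+\frac pL\Re a[u,\Pi u].
\]
Put $u_1=(I-\Pi)u$. By (2.1), $\|u_1\|_p\le CW$. Therefore
\[
|a[u,u_1]|=\bigl|q[u,u_1]+\lambda\|u_1\|^2\bigr|\le C(ZW+\lambda W^2).
\]
Also $2a[u,u]=W^2+q[u,u]$. Using (3.4), we arrive at
\[
\V(X)\ge\frac p{2L}W^2-C(R+L^{-1}WZ+\lambda L^{-1}W^2). \tag{3.13}
\]

Now we bound $\V(X)$ from above. By Lemmas 3.3 and 3.6,
\[
\V(X)\le-\sum_ls_l\Re q[u,\chi_l\Phi_l^2u]+C(R+L^{-1}WY+L^{-2}W^2).
\]
For the terms with $s_l=1$ we use (3.9). For those with $s_l=-1$ we use (3.10); in this case $(\beta_l)_LF=(\beta_l)_L\vartheta_LF$, by Lemma 3.1. Since $Z\le CW$, we get
\[
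\V(X)\le CZ(\|f\|+\|\vartheta_LF\|_{-p})+C\bigl(R+L^{-1}W(Y+Z)+L^{-2}W^2\bigr). \tag{3.14}
\]

Let $0<\rho\le\rho_1$ and $\lambda\le c_*\rho^{2p}/2$. We split $\kappa(\D)\y$ into the parts corresponding to $\kappa<\rho$ and $\kappa\ge\rho$, and apply (2.3) to the second part. This gives $Y\le\rho W+C(\rho)Z$. Combining this with (3.13) and (3.14), we obtain
\[
\begin{aligned}
L^{-1}W^2&\le C_1(\rho+\lambda+L^{-1})L^{-1}W^2+C_1R\\
&\quad+C(\rho)L^{-1}WZ+C_1Z(\|f\|+\|\vartheta_LF\|_{-p}),
\end{aligned}
\]
where $C_1$ does not depend on $\rho$.

Fix $\rho$ and $\lambda_0\le\min\{1,c_*\rho^{2p}/2\}$ so that $C_1(\rho+\lambda_0)\le1/4$. By (3.12), the sum of the last two terms is at most
\[
(1/4+CL^{-1/2})L^{-1}W^2+C(\|\vartheta_LF\|_{-p}^2+R).
\]
This proves (3.7) for $L\ge L_0$, where $L_0$ depends only on the problem data.

Finally, decrease $\lambda_0$ so that $2\lambda_0\|v\|^2\le a[v,v]$ for all $v\in H_0^p(\O_L)$ and $1\le L\le L_0$. This is possible by the Friedrichs inequality. For such $L$ we have $W^2\le3q[u,u]\le CLR$, so (3.7) holds as well. \epf

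\section{The energy in the boundary layer}

We may assume that $\lambda_0\le c_*r_0^{2p}/2$. In this section, the constants $C$ may depend on the function $g$ itself. The number $\lambda_0$ is not changed further.

\subsection{A weighted estimate in a half-space}

\st{Lemma 4.1}{Let $0<s'<s\le1$ and $0\le\lambda\le\lambda_0$. Let $t(x)=\langle x,\nu\rangle+t_0$, where $|\nu|=1$ and $t_0\in\R$. If $v\in H^p(\R^d;\C^n)$ has compact support contained in $\{t\ge0\}$, then
\[
\|e^{-st}v\|_p\le C\|e^{-s't}(A-\lambda)v\|_{-p}.
\]
The constant may depend on $s$ and $s'$, but not on $\nu$, $t_0$ or $\lambda$.}

\pf Let $\wt H^{\pm p}(\Omega)$ be the periodic Sobolev spaces. For $k\in\C^d$ consider the operator
\[
A(k)=\sum_{|\alpha|=p}b_\alpha^*(\D+k)^\alpha\,g\,b(\D+k):\ \wt H^p(\Omega)\to\wt H^{-p}(\Omega).
\]
It is a polynomial in $k$, and $A(k)-A(0)$ is compact. For real $k$, Fourier series show that its form is at least $c_*\kappa(k)^{2p}\|\cdot\|^2_{L_2(\Omega)}$. So $A(k)-\lambda$ is invertible if $k$ is real and $\kappa(k)\ge r_0$.

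Every real line contains such a point, because the open balls of radius $r_0$ about the points of $\wt\Gamma$ are disjoint. By the analytic Fredholm theorem, for each real $k$ the operator $A(k+z\nu)-\lambda$ is invertible for all $z\in\C$ outside a discrete set. In particular, it is invertible on some circle $|z+is|=\delta$ with $0<\delta<s-s'$. On this circle the inverse stays bounded under small changes of $(k,\nu,\lambda)$.

By compactness, there are finitely many such circles $\mathcal C_j$ and a constant $C$ with the following property. For every $k$ in the closure of $\wt\Omega$, every $\nu$ and every $\lambda\in[0,\lambda_0]$, the norm of the inverse is at most $C$ on one of the circles $\mathcal C_j$.

Put $G=(A-\lambda)v$, $v_z=e^{-izt}v$ and $G_z=e^{-izt}G$. Their Gelfand transforms $\wt v_z(k)$ and $\wt G_z(k)$ are entire in $z$, and
$(A(k+z\nu)-\lambda)\wt v_z(k)=\wt G_z(k)$.
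The mean value formula gives
\[
\|\wt v_{-is}(k)\|^2_{\wt H^p(\Omega)}\le C\sum_j\int_{\mathcal C_j}\|\wt G_z(k)\|^2_{\wt H^{-p}(\Omega)}\,|dz|.
\]
Integrating over $k\in\wt\Omega$, we get $\|e^{-st}v\|_p^2\le C\sum_j\int_{\mathcal C_j}\|G_z\|_{-p}^2|dz|$.

On the circles we have $\Re(iz)>s'$. So each derivative of $e^{-(iz-s')t}$ is uniformly bounded on $\{t\ge-1\}$. Since $\supp G\subset\{t\ge0\}$, it follows that $\|G_z\|_{-p}\le C\|e^{-s't}G\|_{-p}$. \epf

\subsection{Domains of class $C^{1,\sigma}$}

Let $\mathcal S_L=\{x\in\O_L:\dist(x,\partial\O_L)<1\}$.

\st{Theorem 4.2}{Let $\partial\O\in C^{1,\sigma}$, $0<\sigma\le1$. For $L\ge1$ and $0\le\lambda\le\lambda_0$, relation \textup{(3.3)} implies
\begin{align}
\|u\|^2_{H^p(\mathcal S_L)}&\le C(L^{-1}W^2+R), \tag{4.1}\\
L^{-1}W^2&\le C(\|\D^pu\|^2_{L_2(\mathcal S_L)}+R). \tag{4.2}
\end{align}}

\pf For bounded $L$, estimate (4.1) follows from (3.4). Let $L$ be large and put $S=L^{\sigma/(1+\sigma)}$. Take $x_*\in\partial\O_L$. In the ball $B(x_*,3S)$, the boundary deviates from its tangent plane at $x_*$ by at most $CS^{1+\sigma}L^{-\sigma}=C$. So there is an affine function $t$, as in Lemma 4.1, such that
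\[
t\ge0\ \text{ on }\overline{\O_L}\cap B(x_*,2S),\qquad t\le C\ \text{ on }\mathcal S_L\cap B(x_*,S).
\]

Fix an integer $\ell$ with $2\ell\sigma/(1+\sigma)\ge2p+1$. Choose functions $\eta_0,\dots,\eta_\ell\in C_0^\infty(B(x_*,2S))$ such that $\eta_0=1$ on $B(x_*,S)$, $\eta_{j+1}=1$ near $\supp\eta_j$, and $|\D^i\eta_j|\le C_iS^{-i}$. Put $s_j=1-j/2\ell$ and $I_j=\|e^{-s_jt}\eta_ju\|_p$. We have
\[
(A-\lambda)\eta_ju=\eta_j(f+F)+[A,\eta_j]\eta_{j+1}u,\qquad j<\ell.
\]
By the Leibniz rule, the operator $e^{-st}[A,\eta_j]e^{st}$ acts from $H^p$ to $H^{-p}$ with norm at most $CS^{-1}$, for $0\le s\le1$. Hence Lemma 4.1, with $s=s_j$ and $s'=s_{j+1}$, gives
\[
I_j\le C\|\eta_\ell(f+F)\|_{-p}+CS^{-1}I_{j+1}.
\]
Also $I_\ell\le C\|\eta_\ell u\|_p$. After $\ell$ steps we obtain
\[
\|u\|^2_{H^p(\mathcal S_L\cap B(x_*,S))}\le CI_0^2\le C\|\eta_\ell(f+F)\|^2_{-p}+CS^{-2\ell}\|\eta_\ell u\|_p^2.
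\]

Let $x_*$ run over a maximal $(S/2)$-separated subset of $\partial\O_L$. The balls $B(x_*,S)$ cover $\mathcal S_L$, and the doubled balls have bounded overlap. Therefore $\sum\|\eta_\ell v\|_{\pm p}^2\le C\|v\|_{\pm p}^2$, where the case $-p$ follows by duality. Summing, we get
\[
\|u\|^2_{H^p(\mathcal S_L)}\le C(Z^2+L^{-2p-1}\|u\|_p^2).
\]
Together with (3.4) and (3.12), this yields (4.1).

To prove (4.2), let $\eta$ be a cutoff as in Lemma 3.5, supported in the $(1/2)$-neighborhood $U$ of $\partial\O_L$. The identity $(F,\varphi)=q[u,\eta\varphi]-(f,\eta\varphi)$ gives
$\|F\|_{-p}\le C(\|u\|_{H^p(U)}+\|f\|)$.
Each ball $B(x,1)$ with $x\in\partial\O_L$ contains a ball of fixed radius on which $u=0$. So $\|u\|_{H^p(B(x,1))}\le C\|\D^pu\|_{L_2(B(x,1))}$, by the Poincar\'e inequality. Covering $U$ by such balls with bounded overlap, we get $\|u\|_{H^p(U)}\le C\|\D^pu\|_{L_2(\mathcal S_L)}$. Now (4.2) follows from (3.7). \epf

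\subsection{Second order operators}

Let $p=1$. Then $F$ is the weak conormal derivative $i\,b(\nu)^*g\,b(\D)u$ on $\partial\O_L$, where $\nu$ is the outer normal. In any Lipschitz domain, the trace inequality $\|v\|_{L_2(\partial\O_L)}\le C\|v\|_1$ holds uniformly in $L\ge1$. Hence
\[
\|\vartheta_LF\|_{-1}\le C\|\vartheta_LF\|_{L_2(\partial\O_L)}, \tag{4.3}
\]
whenever the right-hand side is finite.

\st{Corollary 4.3}{Let $p=1$, let $g$ be Lipschitz, and let $\partial\O\in C^{1,1}$. Let $\Sigma$ be a relatively open subset of $\partial\O$ containing $\Sigma(x_0)$. For $L\ge1$ and $0\le\lambda\le\lambda_0$, relation \textup{(3.3)} implies
\[
\|\nabla u\|^2_{L_2(\partial\O_L)}\le C(L^{-1}W^2+R),\qquad L^{-1}W^2\le C(\|\nabla u\|^2_{L_2(L\Sigma)}+R).
\]}

\pf We use the local $H^2$ estimate for the Dirichlet problem for strongly elliptic systems with Lipschitz coefficients in $C^{1,1}$ domains [Mc, Theorem 4.18]. For a small fixed $r\le1$ and all $x\in\partial\O_L$, it gives
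\[
\|u\|_{H^2(\O_L\cap B(x,r/2))}\le C\bigl(\|u\|_{H^1(\O_L\cap B(x,r))}+\|f+\lambda u\|_{L_2(B(x,r))}\bigr),
\]
uniformly in $L\ge1$. The trace theorem, a covering argument and (4.1) yield the first estimate. The second one follows from (3.7) and (4.3), if we choose $\vartheta$ with $\partial\O\cap\supp\vartheta\subset\Sigma$. \epf

\section{Uniform estimates for the operator $A_{D,\eps}$}

\subsection{Stationary estimates}

Let $0<\eps\le1$. The operator $A_{D,\eps}$ in $L_2(\O;\C^n)$ is generated by the form
\[
a_\eps[u,u]=(g(x/\eps)b(\D)u,b(\D)u),\qquad u\in H_0^p(\O;\C^n).
\]
We consider three observation operators $\B_\eps$ on $\Dom A_{D,\eps}$. Each takes values in a Hilbert space and is specified by the corresponding norm.

\smallskip
\noindent(a) The domain $\O$ is Lipschitz, and $\|\B_\eps u\|=\|\vartheta N_\eps u\|_{(\eps)}$; see (0.5) and (0.6). Here $\vartheta=1$ near the set (3.2).

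\smallskip
\noindent(b) The boundary is of class $C^{1,\sigma}$, and
$\|\B_\eps u\|^2=\eps^{-1}\int_{\{x\in\O:\,\dist(x,\partial\O)<\eps\}}|\D^pu|^2dx$.

\smallskip
\noindent(c) We have $p=1$, $g$ is Lipschitz, $\partial\O\in C^{1,1}$, and
$\|\B_\eps u\|^2=\int_\Sigma|\nabla u|^2dS$. Here $\Sigma\subset\partial\O$ is relatively open and contains the set (3.2); the case $\Sigma=\partial\O$ is included.

\smallskip
In cases (a) and (b), no regularity of $g$ is assumed.

\st{Theorem 5.1}{Let $\B_\eps$ be any of the operators \textup{(a), (b), (c)}. For $0<\eps\le1$, $0\le\lambda\le\lambda_0\eps^{-2p}$ and $u\in\Dom A_{D,\eps}$, we have
\begin{align}
\|\B_\eps u\|^2&\le C\bigl(a_\eps[u,u]+(1+\lambda)^{1/p-1}\|(A_{D,\eps}-\lambda)u\|^2\bigr), \tag{5.1}\\
a_\eps[u,u]&\le C\bigl(\|\B_\eps u\|^2+(1+\lambda)^{1/p-1}\|(A_{D,\eps}-\lambda)u\|^2\bigr). \tag{5.2}
\end{align}
In particular, every normalized eigenfunction with eigenvalue $\lambda\le\lambda_0\eps^{-2p}$ satisfies
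\[
C^{-1}\lambda\le\|\B_\eps u\|^2\le C\lambda.
\]
The number $\lambda_0>0$ depends only on the problem data. In case \textup{(a)} the same is true of $C$. In cases \textup{(b)} and \textup{(c)}, $C$ may also depend on the function $g$.}

\pf Put $L=\eps^{-1}$, $(T_\eps u)(x)=\eps^{d/2}u(\eps x)$ and $f=(A_{D,\eps}-\lambda)u$. The function $T_\eps u$ satisfies (3.3), with $\lambda$, $f$, $F$ replaced by $\eps^{2p}\lambda$, $\eps^{2p}T_\eps f$, $\eps^{2p}T_\eps N_\eps u$. After division by $\eps^{2p+1}$, the quantities $L^{-1}W^2$, $R$ and $\|\vartheta_LF\|_{-p}^2$ become
\[
W_\eps^2=a_\eps[u,u]+\lambda\|u\|^2,\qquad R_\eps=\|f\|\,\|\D u\|+\eps^{2p-1}\|f\|^2,\qquad\|\vartheta N_\eps u\|^2_{(\eps)}.
\]
The squared norms over $\mathcal S_L$ and $L\Sigma$ in (4.2) and Corollary 4.3 turn into the quantities (b) and (c) in the same way. So Theorems 3.2 and 4.2 and Corollary 4.3 give
\[
\|\B_\eps u\|^2\le C(W_\eps^2+R_\eps),\qquad W_\eps^2\le C(\|\B_\eps u\|^2+R_\eps). \tag{5.3}
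\]

Put $\omega=(1+\lambda)^{1/p-1}$. We have $(1+\lambda)\|u\|^2\le CW_\eps^2$. By interpolation,
\[
\|\D u\|\le C\|u\|^{1-1/p}\|\D^pu\|^{1/p}\le C\omega^{1/2}W_\eps.
\]
Since $1+\lambda\le2\eps^{-2p}$, we also have $\eps^{2p-1}\le2\omega$. Thus
$R_\eps\le C(\omega^{1/2}\|f\|W_\eps+\omega\|f\|^2)$,
and the second inequality in (5.3) gives (5.2). Finally, $W_\eps^2\le2a_\eps[u,u]+\|f\|\,\|u\|$ implies $W_\eps^2\le4a_\eps[u,u]+C\omega\|f\|^2$. So the first inequality in (5.3) gives (5.1). \epf

\subsection{The hyperbolic equation}

Let $\H_\eps$ be the span of the eigenfunctions of $A_{D,\eps}$ whose eigenvalues do not exceed $\frac12\lambda_0\eps^{-2p}$.

\st{Theorem 5.2}{Let $\B_\eps$ be any of the operators \textup{(a), (b), (c)}, and let $0<\eps\le1$. Let $u$ be a solution of $\partial_t^2u+A_{D,\eps}u=0$ with initial data in $\H_\eps$, and let $\E=a_\eps[u,u]+\|\partial_tu\|^2$. Then
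\[
C^{-1}T\E\le\int_0^T\|\B_\eps u(t)\|^2dt\le CT\E,\qquad T\ge T_0. \tag{5.4}
\]
If $p\ge2$, then \textup{(5.4)} holds for every $T>0$, with a constant depending on $T$. The constants $C$ and $T_0$ do not depend on $\eps$.}

\pf Let $\A$ be the restriction of $A_{D,\eps}$ to $\H_\eps\ne\{0\}$. By (2.1) and the minimax principle, $\A\ge c_0I$ and the number of eigenvalues in $[0,\Lambda]$ is at most $\mathfrak n(\Lambda)$, with $c_0$ and $\mathfrak n$ independent of $\eps$.

We check Condition 1.1 with $\gamma=1-1/p$. Put $\lambda_*=\lambda_0\eps^{-2p}$. For $\lambda\le\lambda_*$ the condition follows from Theorem 5.1. Let $\lambda>\lambda_*$ and $u\in\H_\eps$. Then $\|(\A-\lambda_*)u\|\le\|(\A-\lambda)u\|$, so (1.1) follows from (5.1) at the point $\lambda_*$. Moreover,
\[
a_\eps[u,u]\le\tfrac12\lambda\|u\|^2\le2\lambda^{-1}\|(\A-\lambda)u\|^2,
\]
and $\lambda\ge c_0$. This gives (1.2). It remains to apply Theorems 1.2 and 1.3. \epf

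\subsection{Boundary control}

Consider the equation $\partial_t^2y+A_\eps y=0$ in $\O\times(0,T)$, with initial data $y_0\in L_2(\O;\C^n)$ and $y_1\in H^{-p}(\O;\C^n)$. We require that $y(t)$ have the same Dirichlet data as a given function $V(t)\in H^p(\R^d;\C^n)$, the \emph{control}. Let $\varphi_j$ be orthonormal eigenfunctions of $A_{D,\eps}$ with eigenvalues $\lambda_j$. By the Green formula, the coefficients $c_j(t)=(y(t),\varphi_j)$ satisfy
\[
c_j''+\lambda_jc_j=-\overline{(N_\eps\varphi_j,V)},\qquad c_j(0)=(y_0,\varphi_j),\quad c_j'(0)=(y_1,\varphi_j). \tag{5.5}
\]
As usual for nonsmooth controls, (5.5) serves as the definition of the solution.

\st{Corollary 5.3}{Let $\O$ be Lipschitz and $0<\eps\le1$. Let $T\ge T_0$ if $p=1$, and $T>0$ if $p\ge2$. For any $y_0$, $y_1$ there is a control $V$, supported in $\supp\vartheta$, such that $c_j(T)=c_j'(T)=0$ for all $\lambda_j\le\frac12\lambda_0\eps^{-2p}$, and
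\[
\int_0^T\sum_{i=0}^p\eps^{2(i-p)+1}\|\D^iV\|^2dt\le C\bigl(\|y_0\|^2+\|y_1\|^2_{H^{-p}(\O)}\bigr). \tag{5.6}
\]
The constant does not depend on $\eps$. For $p=1$, the same bound holds for $\|V\|^2_{L_2(\partial\O\times(0,T))}$.}

\pf We use the duality method of [Li]. For a solution $u=\sum u_j(t)\varphi_j$ as in Theorem 5.2, relation (5.5) gives
\[
\frac d{dt}\sum_j(c_j'\overline{u_j}-c_j\overline{u_j'})=-\overline{(N_\eps u,V)}.
\]
So it suffices to find $V$ such that, for all these solutions,
\[
\int_0^T(N_\eps u,V)\,dt=\overline{(y_1,u(0))-(y_0,\partial_tu(0))}.
\]
By Theorem 5.2 in case (a), the modulus of the right-hand side is at most
\[
C(\|y_0\|+\|y_1\|_{H^{-p}(\O)})\Bigl(\int_0^T\|\vartheta N_\eps u\|^2_{(\eps)}dt\Bigr)^{1/2}.
\]
The square of the norm dual to $\|\cdot\|_{(\eps)}$ is equivalent to the integrand in (5.6), uniformly in $\eps$. The Riesz theorem provides a function $V_1$ that satisfies (5.6) and represents this functional as $\int_0^T(\vartheta N_\eps u,V_1)\,dt$. We put $V=\vartheta V_1$. The last assertion follows from the trace inequality
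$\|V\|^2_{L_2(\partial\O)}\le C(\eps\|\D V\|^2+\eps^{-1}\|V\|^2)$. \epf

\subsection{Sharpness of the spectral range}

The following example is an explicit version of the one-dimensional phenomena described in [ABR] and [CZ]. Let $\varsigma$ be the $1$-periodic function equal to $1$ on $(0,1/3)$ and to $4$ on $(1/3,1)$. Take
\[
p=n=1,\quad b(\D)=\D,\quad g=\operatorname{diag}(\varsigma(x_1),\dots,\varsigma(x_d)),\quad\O=(0,1)^d,
\]
and let $L=\eps^{-1}\ge2$ be an integer.

Let $y$ solve $-(\varsigma y')'=\omega^2y$ with $y(0)=0$ and $(\varsigma y')(0)=1$. The monodromy matrix for the vector $(y,\varsigma y')$ is
\[
\mathcal M=\begin{pmatrix}c^2-s^2/2&3cs/(2\omega)\\-3\omega cs&c^2-2s^2\end{pmatrix},\qquad c=\cos\frac\omega3,\quad s=\sin\frac\omega3.
\]
If $y(L)=0$, then $u(x)=y(x_1)\cdots y(x_d)$ is a Dirichlet eigenfunction in $\O_L$ with eigenvalue $d\omega^2$. For $\omega\asymp1$, the estimates of Theorem 3.2 would mean that $\|F\|_{-1}^2\asymp L^{-1}\|u\|^2$.

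First, let $\omega=3\pi/2$. Then $\mathcal M=\operatorname{diag}(-1/2,-2)$, so $y(x+1)=-2y(x)$ and $y(L)=0$. Near the corner $(L,\dots,L)$, the function $u/\|u\|$ is a translate of a fixed function, up to a factor whose modulus is of order one. Testing $F$ with a fixed function near this corner, we get $\|F\|_{-1}^2\ge c\|u\|^2$. The upper estimate fails by a factor of order $\eps^{-1}$.

Next, choose $\omega\in(0,3\pi/2)$ so that $\frac12\operatorname{tr}\mathcal M=1-\frac94s^2=-\cos(\pi/L)$. Then $4/9\le s^2\le8/9$, so $\mathcal M_{12}\asymp1$. We have $\mathcal M^L=\pm I$ and
\[
|y(j)|=\mathcal M_{12}\,\frac{\sin(\pi j/L)}{\sin(\pi/L)},\qquad j=0,\dots,L.
\]
Hence $\|y\|^2_{L_2(0,L)}\ge cL^3$, while $|\varsigma y'|=1$ at both endpoints. By (4.3), $\|F\|_{-1}^2\le CL^{-3}\|u\|^2$. The lower estimate fails by a factor of order $\eps^{-2}$, even if the whole boundary is observed.

In both cases the eigenvalue of $A_{D,\eps}$ is at most $\frac94\pi^2d\,\eps^{-2}$. Taking the solutions $e^{it\sqrt\lambda}u$, we see that (5.4) fails too. So, for $p=1$ and every $d$, the order of the spectral range in Theorems 5.1 and 5.2 cannot be improved in general.

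\smallskip
\noindent\textbf{Remark 5.4.} We do not determine the best value of $\lambda_0$, or the minimal time $T_0$ for $p=1$. The observed part of the boundary is described by the multiplier condition (3.2); the more general geometric control condition is not treated.

\end{document}
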